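\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathcal{F}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\co}{co}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\newcommand{\step}[1]{\par\medskip\noindent{\em #1}.}

\title[Convexity of drops in convex potentials]{A mass transport approach to convexity of drops in convex potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{49Q10, 49Q22, 52A40}
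\keywords{Almgren's question, convex potential, optimal transport, concave envelope}

\begin{document}

\begin{abstract}
We prove that volume constrained minimisers of the perimeter plus a convex potential energy are convex and unique up to translations, in every dimension and for every volume. This settles Almgren's question for the isotropic surface tension. As the potential may take the value $+\infty$, it also shows that isoperimetric sets inside a convex body are convex. For an arbitrary surface tension we prove that minimisers are connected, with no smoothness or strict convexity assumption, and we enlarge the range of volumes where they are known to be convex. The main tool is a transport argument built on the balls which enclose a convex critical point.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
Let $d\ge2$. The free energy of a drop or crystal which occupies a set of finite perimeter $E\subset\R^d$ is
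\begin{equation}\label{e:en}
\F(E)=P_\Phi(E)+\int_E g,\qquad P_\Phi(E)=\int_{\partial^*E}\Phi(\nu_E)\,d\mathcal H^{d-1},
\end{equation}
where $\partial^*E$ is the reduced boundary and $\nu_E$ the outer normal (see \cite{Maggi}). Our standing assumptions are the following.
\begin{itemize}
\item[-] The surface tension $\Phi$ is convex, positively one-homogeneous and positive outside the origin. In the isotropic case $\Phi(\nu)=|\nu|$, $P_\Phi$ is the perimeter $P$.
\item[-] The potential $g:\R^d\to\R\cup\{+\infty\}$ is convex, lower semicontinuous and coercive, and the interior $\Omega$ of $\{g<+\infty\}$ is not empty.
\end{itemize}
For $0<V<|\Omega|$, equilibrium shapes are the solutions of
\begin{equation}\label{e:min}\tag{$P_V$}
\I(V)=\min_{|E|=V}\F(E).
\end{equation}
We are concerned with a question which goes back to Almgren (see \cite{McCann98,FM}).

\medskip
\noindent{\bf Question:} {\em Does the convexity of $g$ force the minimisers of \eqref{e:min} to be convex?}
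\medskip

For smooth data the answer is positive for small volumes, by the work of Figalli and Maggi \cite{FM}. It is also positive from the \emph{Cheeger volume} on, that is, from the volume which minimises $\I(V)/V$. In that range the constraint can be traded for a Lagrange multiplier; see \cite{ACC,CC} and the recent paper of Bagagiolo, De Philippis and Goldman \cite{BDG}.

For arbitrary volumes, De Philippis and Goldman \cite{DG} proved that minimisers are connected if $\Phi$ is $C^{3,\alpha}$ and uniformly elliptic and $g$ is $C^{1,\alpha}$ and, when $d\geq3$, strictly convex. Together with a theorem of McCann \cite{McCann98}, this gives convexity in the plane for such data. Indrei \cite{Indrei} obtained planar results with less regularity, under an additional condition on $g$. Indrei and Karakhanyan treated radial potentials in \cite{IK1}. In \cite{IK2} they gave an alternative in $\R^3$: either minimisers are convex and unique for all volumes, or a modulus of stability degenerates at a critical volume. For $d\ge3$ the question has remained open even for the perimeter, see \cite{BDG}.

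When $g$ only takes the values $0$ and $+\infty$, the question asks whether the isoperimetric sets inside a convex body are convex. Stredulinsky and Ziemer \cite{SZ} proved this when the boundary of the body contains a great circle of a largest inscribed ball. Rosales \cite{Rosales} proved it for bodies of revolution, and Alter, Caselles and Chambolle \cite{ACC} dealt with volumes above the Cheeger volume.

\subsection{Main results}
Our first theorem answers the question for the isotropic surface tension.

\begin{theorem}\label{thm:main}
Let $\Phi(\nu)=|\nu|$ and $0<V<|\Omega|$. Then every minimiser of \eqref{e:min} is convex, and any two minimisers differ by a translation. If $g$ is strictly convex in $\Omega$, the minimiser is unique.
\end{theorem}

\begin{cor}\label{cor:box}
Let $\Omega\subset\R^d$ be bounded, open and convex, and let $0<V<|\Omega|$. The subset of $\Omega$ of volume $V$ with least perimeter is convex and unique up to translations.
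\end{cor}

\begin{remark}\label{rmk:ellipsoid}
A linear change of variables extends Theorem \ref{thm:main} to $\Phi(\nu)=|L\nu|$ with $L$ invertible. Coercivity is only used to get existence and boundedness. Indeed, a bounded minimiser for a non-coercive potential remains a minimiser if we set $g=+\infty$ outside a large ball.
\end{remark}

The second theorem concerns general surface tensions, including crystalline ones. Its first part is the connectedness theorem of \cite{DG}, freed from all assumptions of smoothness, ellipticity and strict convexity.

\begin{theorem}\label{thm:main2}
Let $\Phi$ and $g$ satisfy the standing assumptions.
\begin{itemize}
\item[(i)] For $0<V<|\Omega|$, every minimiser $E$ of \eqref{e:min} is indecomposable\footnote{That is, it cannot be split into two sets of positive measure whose perimeters add up to $P(E)$.} and $\partial E$ is connected. If $d=2$, then $E$ is convex.
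\item[(ii)] There is a finite $V_s\in(0,|\Omega|]$ such that $\I$ is concave on $(0,V_s)$ and strictly convex on $(V_s,|\Omega|)$. For $V_s<V<|\Omega|$ the minimiser is unique and convex.
\end{itemize}
\end{theorem}

\begin{remark}\label{rmk:cheeger}
If $\I(V)/V$ attains its minimum at some $\bar V<|\Omega|$, the proof shows that $V_s<\bar V$. The range in (ii) is thus strictly larger than the one in \cite{ACC,CC,BDG}. We do not settle Almgren's question when $d\ge3$, $V\le V_s$ and the Wulff shape is not an ellipsoid.
\end{remark}

\subsection{Idea of proof and structure of the paper}
To prove Theorem \ref{thm:main} we first take $g$ smooth and minimise among convex sets only. This produces a convex body $K$ whose mean curvature is $H_{\partial K}=f$, where $f=\mu-g$ is concave. The main point is that \emph{every convex critical point is a global minimiser} (Proposition \ref{prop:comparison}).

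To see this we introduce the function $v$ on $K$ such that $-v(x)$ is the largest standard deviation of a random point of $\overline K$ with mean $x$. The field
\[
Z=\frac{Dv}{\sqrt{1+|Dv|^2}}
\]
extends the normal of $K$. We show that the concavity of $f$ propagates the boundary condition inside $K$, in the sense that the sum of any $d-1$ eigenvalues of $DZ$ is at most $f$. Equivalently, the matrix
\[
M=DZ+(f-\Div Z)\Id
\]
has nonnegative eigenvalues. This matrix acts as a stress which balances the force $-Dg$. Given a competitor $E$, we map $K$ onto $E$ by composing $Dv$ with a Brenier map. The field $Z$ then controls the change of perimeter and $M$ controls the change of potential energy. The sum of the two contributions is pointwise nonnegative.

Several ingredients have a history. The transport argument is modelled on Gromov's proof of the isoperimetric inequality \cite{MS,FMP} and on Cordero-Erausquin's proof of the logarithmic Sobolev inequality \cite{Cordero}. Transport was brought to Almgren's question, in the plane, by McCann \cite{McCann98}. The link between maximal variance and enclosing balls is studied by Lim and McCann \cite{LM}. Our estimates on the envelope which defines $v$ follow the ideas of \cite{ALL,CNS}. The condition on the eigenvalues of $DZ$ is a real analogue of the cone condition of Song and Weinkove \cite{SW} in K\"ahler geometry.

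Theorem \ref{thm:main2} is proved differently. We apply the two-point function of \cite{DG}, in the two-set form of \cite{BDG}, to Minkowski averages. With the Brunn--Minkowski inequality this yields convexity properties of $\I$ which survive when the data degenerate.

Section \ref{sec:pre} contains the preliminary material, and both theorems are proved in Section \ref{sec:proof}. The approximation by smooth data is described in Appendix \ref{sec:ap}.

\section{Notation and preliminaries}\label{sec:pre}

Adding a constant, we assume from now on that $g\ge0$. We write $\F_\mu(E)=\F(E)-\mu|E|$. Sets which differ by a null set are identified. Accordingly, $\partial E$ is the support of $D\chi_E$, and $\co(E)$ is the smallest closed convex set containing almost all of $E$. We denote by $\eta_\eps$ a standard even mollifier.

\subsection{Differential geometry and convex sets}
A \emph{convex body} is a nonempty bounded open convex set. Convex sets which converge in $L^1$ to a convex body also converge in the Hausdorff distance. For sets $E,F$ of finite measure and perimeter and for a convex set $G$ we have
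\begin{equation}\label{e:cut}
P_\Phi(E\cap G)\le P_\Phi(E),\qquad P_\Phi(E\cap F)+P_\Phi(E\cup F)\le P_\Phi(E)+P_\Phi(F).
\end{equation}

We say that the \emph{data are smooth} if $g\in C^\infty(\R^d)$ is uniformly convex, $\Phi\in C^\infty(\R^d\setminus\{0\})$, and $D^2\Phi(\nu)$ is positive definite on $\nu^\perp$ for all $\nu\ne0$. We denote by $A$ the second fundamental form, with the sign for which $A\ge0$ on convex sets. We set $H=\tr A$ and $H^\Phi=\tr(D^2\Phi(\nu)A)$. On a hypersurface where $H^\Phi+g$ is constant, the Jacobi operator is
\[
J\phi=\Div_{\partial E}\big(D^2\Phi(\nu)\nabla\phi\big)+\big(\tr(D^2\Phi(\nu)A^2)-D_\nu g\big)\phi.
\]
If the points of such a hypersurface move with initial velocity $X$, then along their trajectories
\begin{equation}\label{e:lin}
\frac{d}{dt}\Big|_{t=0}(H^\Phi+g)=-J\langle X,\nu\rangle.
\end{equation}
The set $E$ is \emph{stable} if $\int\phi J\phi\le0$ for all smooth $\phi$ compactly supported in the regular part of $\partial E$, with no condition on $\int\phi$.

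\subsection{Optimal transport}
For a convex function $\psi$ we write $\psi^*$ for its Legendre transform, $D^2\psi$ for its pointwise (Alexandrov) Hessian, and $D^2_s\psi\ge0$ for the singular part of its distributional Hessian. We use Brenier's theorem in the form given by McCann \cite{McCann95,McCann97}.

\begin{theorem}\label{thm:brenier}
Let $\rho_0,\rho_1\in L^1(\R^d)$ be nonnegative, with the same positive mass. There is a convex function $\varphi$ such that $D\varphi$ pushes $\rho_0$ forward to $\rho_1$. If $\psi=\varphi^*$, then for $\rho_0$-a.e.\ $p$ and $y=D\varphi(p)$,
\[
D\psi(y)=p,\qquad D^2\psi(y)=(D^2\varphi(p))^{-1},\qquad \rho_0(p)=\rho_1(y)\det D^2\varphi(p).
\]
\end{theorem}

Throughout the paper $\Psi(p)=\sqrt{1+|p|^2}$. Note that
\begin{equation}\label{e:Psi}
D^2\Psi=\frac{\Id-D\Psi\otimes D\Psi}{\Psi}\ge\frac{\Id}{\Psi^{3}},\qquad (D^2\Psi(p))^{-1}=\Psi(p)(\Id+p\otimes p).
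\end{equation}

\begin{lemma}\label{lm:per}
Let $E$ be a bounded set of finite perimeter contained in an open convex set $G$, and let $\psi:G\to\R$ be convex. Then
\[
\D(E,\psi):=P(E)-\int_E\tr\big(D^2\Psi(D\psi)D^2\psi\big)\ge0.
\]
If $G'\Subset G$ is open and $|D\psi|\le L$ in $G'$, then $P(E;G')\le C(L)\D(E,\psi)$. If in addition $G'\subset E$, then $|D_s^2\psi|(G')\le C(L)\D(E,\psi)$.
\end{lemma}

\begin{proof}
For large $j$, let $\psi_j$ be the convolution of $x\mapsto\inf_{y\in G}(\psi(y)+j|x-y|)$ with $\eta_{1/j}$. It is smooth and convex on $\R^d$, and on any compact subset of $G$ it eventually equals $\psi*\eta_{1/j}$. The field $Y_j=D\Psi(D\psi_j)$ satisfies $|Y_j|\le1$ and $\Div Y_j\ge0$. The divergence theorem gives
\[
\limsup_j\int_E\Div Y_j\le P(E)-\Big(1-\frac{L}{\sqrt{1+L^2}}\Big)P(E;G').
\]
On compact subsets of $G$ we eventually have $D^2\psi_j=D^2\psi*\eta_{1/j}+D^2_s\psi*\eta_{1/j}$. Both terms are nonnegative and the first converges a.e.\ to $D^2\psi$. By Fatou's lemma,
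\[
\liminf_j\int_E\Div Y_j\ge\int_E\tr\big(D^2\Psi(D\psi)D^2\psi\big).
\]
If $G'\subset E$, then by \eqref{e:Psi} the second term adds at least $(1+L^2)^{-3/2}\tr D^2_s\psi(G')$ to the right-hand side.
\end{proof}

\subsection{Properties of minimisers}
We rely on the following results of De Philippis and Goldman.

\begin{theorem}[\cite{DG}]\label{thm:DG}
Assume that the data are smooth.
\begin{itemize}
\item[(i)] For every $\mu\in\R$, the functional $\F_\mu$ has an unconstrained minimiser, and every such minimiser is convex (possibly empty).
\item[(ii)] The boundary of a minimiser $E$ of \eqref{e:min} is smooth outside a closed $\mathcal H^{d-3}$-null set, and $H^\Phi+g$ is constant on the regular part. If $E$ is stable, then it is a smooth convex body.
\end{itemize}
\end{theorem}

Item (i) and the first half of (ii) are Theorems 1.4 and 2.1 in \cite{DG}. The second half of (ii) is Case 1 in the proof of Theorem 1.1 there, together with Lemma 2.2 there. (The numbering is that of the 2018 preprint.)

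The next facts are standard. We include the proofs because $g$ may be infinite.

\begin{lemma}\label{lm:basic}
Under the standing assumptions the following hold.
\begin{itemize}
\item[(i)] For $0<V<|\Omega|$, minimisers of \eqref{e:min} exist and are bounded.
\item[(ii)] If $E$ is a minimiser and $F\supset E$ is bounded, then $P_\Phi(E)\le P_\Phi(F)$.
\item[(iii)] As $V\to0$, $\I(V)\to0$ and $\I(V)/V\to\infty$. If $|\Omega|=\infty$, then $\I(V)/V\to\infty$ also as $V\to\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
Existence follows from the direct method. A minimiser $E$ lies in $\Omega$ and $0<|E|<|\Omega|$, so $P(E;B)>0$ for some ball $B\Subset\Omega$. By a deformation inside $B$ we can add any small volume $m$ at an energy cost of at most $Cm$ (see \cite[Lemma 17.21]{Maggi}). We apply this to $E\cap B(0,r)$, with $r$ large and $m=|E\setminus B(0,r)|$. Minimality and \eqref{e:cut} give $m\inf_{|x|\ge r}g\le Cm$, hence $m=0$ for large $r$.

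In (ii), by \eqref{e:cut} we may assume that $F\subset\Omega$ and $|F|>V$. There are $t\in\R$ and a convex set $G$ such that
\begin{equation}\label{e:bathtub}
\{g<t\}\subset G\subset\{g\le t\},\qquad |F\cap G|=V.
\end{equation}
Indeed, $\{g=t\}$ is a null set unless $t=\min g$, and in that case we can cut it with a half-space. Then $\int_{F\cap G}g\le\int_Eg$, so $P_\Phi(E)\le P_\Phi(F\cap G)\le P_\Phi(F)$.

The three limits in (iii) follow respectively from comparison with small balls, from the isoperimetric inequality and from coercivity.
\end{proof}

We now construct convex critical points of any given volume. The argument uses one step of the scheme of \cite{ATW}, which is known to preserve convexity \cite{CC}.

\begin{lemma}\label{lm:critical}
Assume that the data are smooth and $\Phi(\nu)=|\nu|$. For every $V>0$ there are a smooth convex body $K$ with $|K|=V$ and $\mu\in\R$ such that $H_{\partial K}+g=\mu$ on $\partial K$.
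\end{lemma}

\begin{proof}
Let $K$ minimise $\F$ among convex sets of volume $V$. Set
\[
m(F)=(d-1)P(F)+\int_F\big(dg+\langle x,Dg\rangle\big),\qquad \mu=\frac{m(K)}{dV}.
\]
Let $F$ be convex with $\delta=|F\Delta K|$ small, so that $F$ lies in a fixed ball. Put $\tau=(V/|F|)^{1/d}$ and $e=\F_\mu(F)-\F_\mu(K)$. We have $\tau-1=(V-|F|)/(dV)+O(\delta^2)$ and $m(F)=dV\mu+(d-1)e+O(\delta)$. Therefore
\begin{align*}
0\le\F(\tau F)-\F(K)&=\F(F)-\F(K)+(\tau-1)m(F)+O(\delta^2)\\
&=(1+O(\delta))e+O(\delta^2).
\end{align*}
Hence, for convex $F$ close to $K$ in $L^1$,
\begin{equation}\label{e:almost}
\F_\mu(F)\ge\F_\mu(K)-C|F\Delta K|^2.
\end{equation}

Let $s$ be the signed distance to $\partial K$, negative in $K$. It is convex and Lipschitz. Mollifying $s$, applying Theorem \ref{thm:DG}(i) and passing to the limit, we find for every $\Lambda>0$ a convex set $F_\Lambda$ which minimises $\F_\mu(F)+\Lambda\int_Fs$ among all sets. Comparison with $K$ gives
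\[
\F_\mu(F_\Lambda)+\Lambda\int_{F_\Lambda\Delta K}|s|\le\F_\mu(K).
\]
Since $|\{|s|<t\}|\le Ct$ for $t\le1$, the integral is at least $C^{-1}\min(|F_\Lambda\Delta K|,1)^2$. As $\F_\mu$ is bounded below, $|F_\Lambda\Delta K|\to0$ when $\Lambda\to\infty$. Then \eqref{e:almost} forces $F_\Lambda=K$ for large $\Lambda$.

Thus $K$ minimises $\F_\mu(F)+\Lambda\int_Fs$ among all sets. Since $s=0$ on $\partial K$, the Lipschitz functions which locally describe $\partial K$ are weak solutions of the equation $H=\mu-g$. They are smooth by elliptic regularity.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:main2}}\label{sec:proof}

\subsection{The key computation}
Let $K$ be a convex body of class $C^2$. The concave envelope of $|x|^2$ on $\overline K$ is
\begin{equation}\label{e:q}
q(x)=\max\Big\{\sum_it_i|y_i|^2\ :\ y_i\in\overline K,\ t_i>0,\ \sum_it_i=1,\ \sum_it_iy_i=x\Big\}.
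\end{equation}
By Carath\'eodory's theorem the maximum is attained with at most $d+1$ points. In $K$ we define
\begin{equation}\label{e:v}
v=-\sqrt{q-|x|^2},\qquad Z=D\Psi(Dv),\qquad R=|v|\,\Psi(Dv).
\end{equation}

\begin{lemma}\label{lm:key}
Let $f:\overline K\to\R$ be concave, with $H_{\partial K}\le f$ on $\partial K$.
\begin{itemize}
\item[(i)] We have $v\in C^{1,1}_{\rm loc}(K)$, $-\diam K\le v<0$ and $R\ge\frac12\diam K$. The map $Dv$ is a locally bi-Lipschitz homeomorphism of $K$ onto $\R^d$. The field $Z$ extends continuously to $\overline K$, with $Z=\nu_K$ on $\partial K$.
\item[(ii)] Almost everywhere in $K$,
\begin{equation}\label{e:lower}
D^2v\ge\frac1R\big(D^2\Psi(Dv)\big)^{-1}\ge\frac{\Id}{\diam K}
\end{equation}
and
\begin{equation}\label{e:upper}
0\le\Div Z\le f+\frac1R.
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
Fix $x\in K$ and an optimal family $(t_i,y_i)$ in \eqref{e:q} with at most $d+1$ points.

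\step{Step 1: The enclosing ball}
Let $\ell\ge q$ be an affine function with $\ell(x)=q(x)$. We can write it as
\[
\ell(y)=|y|^2+r^2-|y-c|^2,\qquad c=\tfrac12D\ell.
\]
The inequality $\ell\ge|\cdot|^2$ on $K$ means that $K\subset B(c,r)$. Moreover
\[
0=\ell(x)-q(x)=\sum_it_i(r^2-|y_i-c|^2),
\]
so every $y_i$ is a point where $\partial K$ touches $\partial B(c,r)$. Writing $\nu_i$ and $A_i$ for the normal and the second fundamental form of $\partial K$ at $y_i$, we get
\begin{equation}\label{e:contact}
\nu_i=\frac{y_i-c}{r},\qquad rA_i-\Id\ge0\ \text{ on }\nu_i^\perp.
\end{equation}
We also have $v(x)^2=r^2-|x-c|^2=\sum_it_i|y_i-x|^2$, which gives the bounds on $v$. The function $\ell-q$ is convex and nonnegative on $\overline K$, vanishes on the convex hull of the $y_i$, and satisfies
\begin{equation}\label{e:gap}
(\ell-q)(y)\le r^2-|y-c|^2.
\end{equation}

\step{Step 2: Regularity}
Let $\delta=\dist(x,\partial K)$. The constants in this step depend only on $K$ and on a lower bound for $\delta$. As $q$ is bounded and concave, $|c|+r\le C$. One of the weights, say $t_0$, is at least $1/(d+1)$. Then $x''=x+(x-y_0)/(d+1)$ lies in the convex hull of the $y_i$. The midpoint $x'$ of $x$ and $x''$ satisfies
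\[
(\ell-q)(x')=0,\qquad B(x',\delta/2)\subset K,\qquad |x-x'|\ge\frac{\delta}{2d+2}.
\]
The radial projection from $x'$ onto $\partial K$ sends $x$ to $y_0$. For $|z|\le\delta/(4d+4)$, it therefore sends $x+z$ to a point $y$ with $|y-y_0|\le C|z|$. By convexity, \eqref{e:gap} and the $C^2$ regularity of $\partial K$,
\[
0\le(\ell-q)(x+z)\le r^2-|y-c|^2\le2r\langle\nu_0,y_0-y\rangle\le C|z|^2.
\]
Hence $q$ and $v$ belong to $C^{1,1}_{\rm loc}(K)$, and $c=Dq(x)/2$. Differentiating \eqref{e:v} we obtain
\begin{equation}\label{e:Z}
Dv(x)=\frac{x-c}{|v(x)|},\qquad R(x)=r\ge\frac{\diam K}2,\qquad Z(x)=\frac{x-c}{r}=\sum_it_i\nu_i.
\end{equation}

Now let $x\to\bar x\in\partial K$. Along a subsequence the weights and the points $y_i$ converge. The limit points which keep a positive weight have barycentre $\bar x$. They thus lie in the supporting hyperplane at $\bar x$, and their normal is $\nu_K(\bar x)$. By \eqref{e:Z}, $Z(x)\to\nu_K(\bar x)$.

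\step{Step 3: The lower bound}
From now on assume that $Dq$ is differentiable at $x$, and set $N=-\frac12D^2q(x)\ge0$. By \eqref{e:Z} and \eqref{e:Psi}, at $x$ we have
\[
D^2v=\frac{\Id+Dv\otimes Dv+N}{|v|}=\frac1R\big(D^2\Psi(Dv)\big)^{-1}+\frac N{|v|}.
\]
This proves \eqref{e:lower}. In particular $v$ is uniformly convex. Since $|Z|\to1$ at $\partial K$, we have $|Dv|\to\infty$ there. So $Dv$ maps $K$ onto $\R^d$, and (i) is proved. Multiplying the last formula by $D^2\Psi(Dv)$ and taking the trace, we find
\begin{equation}\label{e:divZ}
R\Div Z=d+\tr N-\langle NZ,Z\rangle\geq0.
\end{equation}

\step{Step 4: The upper bound}
Choose vectors $\xi_i\in\nu_i^\perp$ and $C^2$ curves $y_i(s)$ in $\partial K$ with $y_i(0)=y_i$ and $y_i'(0)=\xi_i$. By convexity and \eqref{e:gap},
\[
(\ell-q)\Big(\sum_it_iy_i(s)\Big)\le\sum_it_i\big(r^2-|y_i(s)-c|^2\big).
\]
Both sides vanish to first order at $s=0$. Comparing the coefficients of $s^2$ gives
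\begin{equation}\label{e:second}
\langle N\xi,\xi\rangle\le\sum_it_i\langle(rA_i-\Id)\xi_i,\xi_i\rangle,\qquad \xi=\sum_it_i\xi_i.
\end{equation}
We claim that
\begin{equation}\label{e:claim}
\tr N-\langle NZ,Z\rangle\le\sum_it_i\big(rH_{\partial K}(y_i)-(d-1)\big).
\end{equation}
If $N=0$ this follows from \eqref{e:contact}, so let $N\neq0$.

Since $\ell-q$ vanishes on the segment $[x,y_i]$, the vector $\nu_i-Z=(y_i-x)/r$ belongs to $\ker N$. Hence $Z$ and all the $\nu_i$ have the same orthogonal projection onto the range of $N$. Choose an orthonormal basis $e_1,\dots,e_k$ of this range such that the projection is $ae_1$ with $a\ge0$. Then $a\le|Z|<1$, and with $b=\sqrt{1-a^2}$ we can write
\[
\nu_i=ae_1+b\,\omega_i,\qquad\omega_i\in\ker N,\quad|\omega_i|=1.
\]
For each $i$ the vectors
\[
\xi_i^1=be_1-a\omega_i,\qquad\xi_i^j=e_j\quad(2\le j\le k)
\]
are orthonormal and orthogonal to $\nu_i$. We apply \eqref{e:second} to $(\xi_i^j)_i$ and sum over $j$. On the left we obtain
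\[
b^2\langle Ne_1,e_1\rangle+\sum_{j\ge2}\langle Ne_j,e_j\rangle=\tr N-\langle NZ,Z\rangle.
\]
On the right, by \eqref{e:contact}, each partial trace of $rA_i-\Id$ is at most its full trace on $\nu_i^\perp$. This proves \eqref{e:claim}.

Finally $\sum_it_iH_{\partial K}(y_i)\le\sum_it_if(y_i)\le f(x)$ by concavity. So \eqref{e:divZ} and \eqref{e:claim} give $R\Div Z\le Rf+1$, which is \eqref{e:upper}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
In this subsection $\Phi(\nu)=|\nu|$. Let $K$ and $v$ be as above. By Lemma \ref{lm:key}, the inverse $Dv^*:\R^d\to K$ of $Dv$ is Lipschitz with constant $\diam K$. The push-forward of $\chi_K$ by $Dv$ has density $\rho_0=\det D^2v^*$, which is positive a.e.\ in $\R^d$.

Given a bounded set of finite perimeter $E$ with $|E|=|K|$, let $\varphi$ and $\psi$ be given by Theorem \ref{thm:brenier} with $\rho_1=\chi_E$. Then $\varphi$ is Lipschitz on $\R^d$ and $\psi$ is finite in the interior of $\co(E)$. The maps
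\[
S=D\varphi\circ Dv:K\to E,\qquad T=Dv^*\circ D\psi:E\to K
\]
preserve the Lebesgue measure and are a.e.\ inverse to each other. We write $\nabla T=D^2v^*(D\psi)D^2\psi$ for the approximate differential of $T$. Almost everywhere in $E$ it has positive eigenvalues and determinant one, so $\tr\nabla T\ge d$.

\begin{prop}\label{prop:comparison}
Let $g\in C^1(\R^d)$ be convex, and let $K$ be a convex body of class $C^2$ such that $H_{\partial K}+g=\mu$ on $\partial K$ for some $\mu\in\R$. Then, for every $E$ as above,
\begin{equation}\label{e:comparison}
\F(E)-\F(K)\ge\D(E,\psi)+\int_E\frac{\tr\nabla T-d}{R\circ T}\ge0.
\end{equation}
\end{prop}

\begin{proof}
We may assume that $0\in K$. We apply Lemma \ref{lm:key} with $f=\mu-g$ and set, a.e.\ in $K$,
\[
Q=D^2v,\qquad\Gamma=Q^{1/2}D^2\Psi(Dv)Q^{1/2},\qquad U=Q^{1/2}D^2\varphi(Dv)Q^{1/2},
\]
and
\[
\sigma=f-\Div Z,\qquad M=DZ+\sigma\Id.
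\]
The matrices $\Gamma$ and $U$ are symmetric. By \eqref{e:lower}, \eqref{e:upper} and Theorem \ref{thm:brenier},
\begin{equation}\label{e:signs}
\Gamma\ge\frac{\Id}R,\qquad\sigma\ge-\frac1R,\qquad U>0,\qquad\det U=1.
\end{equation}
In particular $QM=Q^{1/2}(\Gamma+\sigma\Id)Q^{1/2}$ is symmetric and nonnegative.

\step{Step 1: The surface energy}
The field $Z$ has bounded divergence and equals $\nu_K$ on $\partial K$. Applying the divergence theorem on $tK$ and letting $t\uparrow1$ gives the first identity in
\begin{equation}\label{e:perimeters}
P(K)=\int_K\Div Z=\int_K\tr\Gamma,\qquad P(E)=\D(E,\psi)+\int_K\tr(\Gamma U^{-1}).
\end{equation}
The formula for $P(E)$ is the definition of $\D$, after the change of variables $S$.

\step{Step 2: Balance of forces}
We claim that
\begin{equation}\label{e:balance}
\int_K\tr(M\,DX)=\int_K\langle Dg,X\rangle
\end{equation}
for every Lipschitz field $X$ which is a constant multiple of $x$ near $\partial K$. If $X$ has compact support, then $\int\tr(DZ\,DX)=\int\Div Z\,\Div X$. The left-hand side is then $\int f\Div X$, and \eqref{e:balance} follows by integrating by parts. It remains to consider $X=x$. By Minkowski's formula,
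\[
(d-1)P(K)=\int_{\partial K}H_{\partial K}\langle x,\nu_K\rangle=\int_K\big(df-\langle Dg,x\rangle\big).
\]
Since $\tr M=df-(d-1)\Div Z$, the claim follows from \eqref{e:perimeters}.

\step{Step 3: The potential energy}
Let $\varphi_\eps=\varphi*\eta_\eps$. Since $0\in K$ and $v\le0$, we have $v^*(p)\ge\dist(0,\partial K)|p|$. We can thus fix $L>0$ such that $Lv^*-\varphi_\eps\to+\infty$ at infinity. Let $\theta$ be smooth and convex, with $\theta(t)=\max(t,0)$ for $|t|\ge1$. For $k>0$ put
\[
\zeta=\varphi_\eps+\theta(Lv^*-\varphi_\eps-k).
\]
This function is $C^{1,1}$, and it is convex because $0\le\theta'\le1$ and $\theta''\ge0$. It equals $Lv^*-k$ outside a compact set. So $X=D\zeta\circ Dv$ equals $Lx$ near $\partial K$ and is admissible in \eqref{e:balance}. This gives
\[
\int_K\langle Dg,D\zeta(Dv)\rangle=\int_K\tr\big(QM\,D^2\zeta(Dv)\big).
\]
The integrand on the left is bounded uniformly in $k$ and $\eps$, and the one on the right is nonnegative. On any compact set, $\zeta=\varphi_\eps$ for large $k$. We let $k\to\infty$ and then $\eps\to0$. Fatou's lemma yields
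\[
\int_K\langle Dg,S\rangle\ge\int_K\tr\big(QM\,D^2\varphi(Dv)\big)=\int_K\tr\big((\Gamma+\sigma\Id)U\big).
\]
We subtract \eqref{e:balance} with $X=x$ and use the convexity of $g$ to get
\begin{equation}\label{e:potential}
\int_Eg-\int_Kg\ge\int_K\langle Dg,S-x\rangle\ge\int_K\tr\big((\Gamma+\sigma\Id)(U-\Id)\big).
\end{equation}

\step{Step 4: Conclusion}
By \eqref{e:perimeters} and \eqref{e:potential},
\[
\F(E)-\F(K)\ge\D(E,\psi)+\int_K\Big(\tr\big(\Gamma(U+U^{-1}-2\Id)\big)+\sigma\tr(U-\Id)\Big).
\]
We have $U+U^{-1}-2\Id\ge0$, and $\tr(U-\Id)\ge0$ since $\det U=1$. By \eqref{e:signs} the integrand is therefore at least
\[
\frac1R\tr(U+U^{-1}-2\Id)-\frac1R\tr(U-\Id)=\frac{\tr U^{-1}-d}{R}.
\]
Since
\begin{equation}\label{e:conj}
(\nabla T)\circ S=Q^{-1/2}U^{-1}Q^{1/2},
\end{equation}
a change of variables gives the first inequality in \eqref{e:comparison}. The second follows from Lemma \ref{lm:per}.
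\end{proof}

The remainder terms in \eqref{e:comparison} depend only on $K$ and $E$. This allows us to reach non-smooth potentials by approximation.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $g_n$ and $\F_n$ be as in Lemma \ref{lm:approx}. Let $K_n$ and $\mu_n$ be given by Lemma \ref{lm:critical} for $g_n$ and $V$. By Proposition \ref{prop:comparison} and Lemma \ref{lm:basic}(i), $K_n$ minimises $\F_n$ with volume $V$. Up to a subsequence, $K_n$ thus converges to a convex minimiser $K$ of \eqref{e:min}. In particular $\diam K_n$ and $P(K_n)$ are bounded above and away from zero.

Let $E$ be any minimiser of \eqref{e:min}, and let $G$ be the interior of $\co(E)$. Denote by $v_n,Z_n,R_n,\psi_n,T_n$ the objects associated with $K_n$ and $E$. Since $\F_n(E)-\F_n(K_n)\to0$, \eqref{e:comparison} gives
\begin{equation}\label{e:tozero}
\D(E,\psi_n)\to0,\qquad\int_E\frac{\tr\nabla T_n-d}{R_n\circ T_n}\to0.
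\end{equation}

\step{Step 1: A gradient bound}
The sublevel sets of $v_n$ are convex subsets of $K_n$. By the coarea formula,
\[
\int_E|D\psi_n|=\int_{K_n}|Dv_n|\le\diam(K_n)P(K_n)\le C.
\]
Fix an open set $G'\Subset G$ and let $2\delta=\dist(G',\partial G)$. For a unit vector $e$ set
\[
E_e=\Big\{y\in E:\ \langle y,e\rangle>\sup_{z\in G}\langle z,e\rangle-\delta\Big\}.
\]
The measure of $E_e$ is positive and continuous in $e$, hence bounded below. Let $x\in G'$ and $D\psi_n(x)=te$ with $t\ge0$. For a.e.\ $y\in E_e$, monotonicity gives
\[
\diam(G)|D\psi_n(y)|\ge\langle D\psi_n(y),y-x\rangle\ge t\langle e,y-x\rangle\ge t\delta.
\]
Integrating over $E_e$ we obtain $|D\psi_n|\le L$ in $G'$, with $L$ independent of $n$.

\step{Step 2: Convexity}
By Lemma \ref{lm:per} and \eqref{e:tozero}, $P(E;G')=0$. As $G'$ is arbitrary and $G$ is connected, $E=G$. So $E$ is convex.

\step{Step 3: Uniqueness}
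Since $K\subset\Omega$ and $|K|<|\Omega|$, there is $X\in C^1_c(\Omega;\R^d)$ with $\int_K\Div X=1$. The equation of $K_n$ gives
\[
\mu_n\int_{K_n}\Div X=\int_{\partial K_n}\big(\Div_{\partial K_n}X+g_n\langle X,\nu_{K_n}\rangle\big),
\]
so $\mu_n$ is bounded. As $g_n\ge0$, \eqref{e:upper} yields $\Div Z_n\le C$. Together with \eqref{e:Psi}, \eqref{e:v} and \eqref{e:lower}, this shows that a.e.\ on $\{|Dv_n|\le L\}$,
\[
C^{-1}\Id\le D^2v_n\le C\,\Id,\qquad R_n\le C.
\]
By Step 1 these bounds hold at $T_n(x)$ for a.e.\ $x\in G'$.

Let $s_n=\tr\nabla T_n-d$. If $\lambda_j$ are the eigenvalues of $\nabla T_n$, then $s_n=\sum_j(\lambda_j-1-\log\lambda_j)$, and so $|\lambda_j-1|\le C(s_n+\sqrt{s_n})$. By \eqref{e:conj} and \eqref{e:tozero}, it follows that $\nabla T_n\to\Id$ in $L^1(G')$.

Since $Dv_n^*$ is uniformly Lipschitz, $T_n$ belongs to $BV(G')$ and the singular part of $DT_n$ is bounded by $C|D_s^2\psi_n|$. Its mass in $G'$ tends to zero, by Lemma \ref{lm:per} and \eqref{e:tozero}. Thus $|D(T_n-x)|(G')\to0$ for every $G'\Subset E$. The maps $T_n$ are uniformly bounded, so a subsequence converges in $L^1(E)$ to a translation $x\mapsto x+a$. As $T_n$ pushes $\chi_E$ forward to $\chi_{K_n}$, we conclude that $E+a=K$.

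If $g$ is strictly convex in $\Omega$ and $a\neq0$, then $E+a/2$ has less energy than $E$. Hence $a=0$ in that case.
\end{proof}

Corollary \ref{cor:box} is the case where $g=0$ on $\overline\Omega$ and $g=+\infty$ elsewhere.

\subsection{Proof of Theorem \ref{thm:main2}}
We now allow any surface tension and begin with smooth data. Formula \eqref{e:Js} below is the two-point computation of \cite[Lemma 3.2]{DG} and \cite[Lemma 3.3]{BDG}, of which we give a short derivation.

\begin{lemma}\label{lm:incl}
Assume that the data are smooth. Let $K,K_0,K_1$ be smooth convex bodies on whose boundaries $H^\Phi+g$ equals the constants $\mu,\mu_0,\mu_1$ respectively. If $K$ is stable and $\mu_0+\mu_1\le2\mu$, then $\frac12(K_0+K_1)\subset K$.
\end{lemma}

\begin{proof}
For $x\in\partial K$ let $S_i(x)=\max_{y\in\overline K_i}\langle\nu_K(x),y-x\rangle$. We must show that $S_0+S_1\le0$. By stability, the first eigenfunction $\phi>0$ of $J$ satisfies $J\phi\le0$. Suppose that $(S_0+S_1)/\phi$ has a maximum $\tau>0$ at $\bar x$. Let $y_i\in\partial K_i$ realise $S_i(\bar x)$. Then $\nu_{K_i}(y_i)=\nu_K(\bar x)$, and at least one of the $y_i$ differs from $\bar x$.

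Choose coordinates with $\nu_K(\bar x)=e_d$. Near $\bar x$ and $y_i$, parametrise $\partial K$ and $\partial K_i$ by $\bar x+(z,a(z))$ and $y_i+(z,a_i(z))$, where $a$ and $a_i$ vanish to first order at $0$. Let $X_i$ be the local vector field on $\partial K$ which joins the points with the same $z$:
\[
X_i=y_i-\bar x+(a_i-a)(z)\,e_d.
\]
The smooth function $s_i=\langle X_i,\nu_K\rangle$ satisfies $s_i\le S_i$, with equality at $\bar x$. The map $x+tX_i(x)$ sends $\partial K$ to a translate of the graph of $(1-t)a+ta_i$. At the image of $\bar x$, the quantity $H^\Phi+g$ therefore equals
\[
(1-t)H^\Phi_{\partial K}(\bar x)+tH^\Phi_{\partial K_i}(y_i)+g\big(\bar x+t(y_i-\bar x)\big).
\]
By \eqref{e:lin},
\begin{equation}\label{e:Js}
Js_i(\bar x)=\mu-\mu_i+g(y_i)-g(\bar x)-\langle Dg(\bar x),y_i-\bar x\rangle.
\end{equation}
The strict convexity of $g$ gives $J(s_0+s_1)(\bar x)>0$. On the other hand $\tau\phi$ touches $s_0+s_1$ from above at $\bar x$, so $J(s_0+s_1)(\bar x)\le\tau J\phi(\bar x)\le0$. This is a contradiction.
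\end{proof}

\begin{lemma}\label{lm:profile}
Assume that the data are smooth. There is $V_s\in(0,\infty)$ such that:
\begin{itemize}
\item[(i)] $\I$ is continuous on $(0,\infty)$, concave on $(0,V_s]$, and $\I'(V_s^-)\ge\I'(V_s^+)$;
\item[(ii)] $\I$ is $C^1$ on $(V_s,\infty)$, and $r\mapsto\I'(r^d)$ is increasing and convex for $r^d>V_s$;
\item[(iii)] for $V>V_s$ the minimiser $K_V$ is unique and convex, and it increases with $V$.
\end{itemize}
\end{lemma}

\begin{proof}
By compactness, $\I$ is lower semicontinuous. If $E$ minimises \eqref{e:min}, the smooth function $W\mapsto\F((W/V)^{1/d}E)$ touches $\I$ from above at $V$. Hence $\I$ is continuous and has no convex corners.

Call $V$ a \emph{stable volume} if $W\mapsto\I(W)-\mu W$ has a local minimum at $V$ for some $\mu$. Such volumes exist, since by Lemma \ref{lm:basic}(iii) this function attains its minimum on $(0,\infty)$ when $\mu$ is large. At a stable volume, $\I$ is differentiable with $\I'(V)=\mu$, and any minimiser $K_V$ minimises $\F_\mu$ among sets of volume close to $V$. So $K_V$ satisfies $H^\Phi+g=\mu$ and is stable. By Theorem \ref{thm:DG}(ii) it is a smooth convex body. Lemma \ref{lm:incl} with $K_0=K_1$ shows that, for stable volumes $V$ and $W$,
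\begin{equation}\label{e:nested}
\I'(W)\le\I'(V)\quad\Longrightarrow\quad K_W\subset K_V.
\end{equation}
In particular $K_V$ is unique, and $\I'$ is strictly increasing on the set of stable volumes.

Let $V$ be a stable volume. We claim that $\I$ is convex on $[V,\infty)$. If not, there is a maximal interval $(a,b)$ on which $\I$ lies strictly above its convex envelope on $[V,\infty)$. It is bounded, since $\I$ is superlinear. Let $\mu$ be the slope of the envelope on it. Then $b$ is stable with $\I'(b)=\mu$. Also $a$ is stable with $\I'(a)\ge\mu$, whether $a>V$ or $a=V$. This contradicts the strict monotonicity of $\I'$ and proves the claim.

Let $V_s$ be the infimum of the stable volumes. Then $\I$ is convex on $(V_s,\infty)$, all these volumes are stable, and $\I$ is $C^1$ there. Lemma \ref{lm:basic}(iii) prevents $\I$ from being convex near $0$, so $V_s>0$. Since $(0,V_s)$ contains no stable volume, $\I$ is concave there. With \eqref{e:nested} we have (i) and (iii).

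Finally, let $m(r)=\I'(r^d)$. Given $r_0,r_1>V_s^{1/d}$, choose $r$ between them with $2m(r)=m(r_0)+m(r_1)$. Lemma \ref{lm:incl} gives $\frac12(K_{r_0^d}+K_{r_1^d})\subset K_{r^d}$. By the Brunn--Minkowski inequality, $r\ge(r_0+r_1)/2$. As $m$ is continuous and increasing, it is convex.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
Let $\F_n$ and $\I_n$ be as in Lemma \ref{lm:approx}, and let $V_n=r_n^d$ be the thresholds given by Lemma \ref{lm:profile}. Up to a subsequence, $V_n\to V_\infty=r_\infty^d\in[0,\infty]$.

\step{Step 1: The shape of $\I$}
On $(0,|\Omega|)$, the function $\I$ is concave to the left of $V_\infty$ and convex to its right. By Lemma \ref{lm:basic}(iii), $V_\infty>0$. If $V_\infty\ge|\Omega|$, the same lemma shows that $|\Omega|<\infty$, and we set $V_s=|\Omega|$.

Assume now that $V_\infty<|\Omega|$. On $(r_\infty,|\Omega|^{1/d})$ the functions $m_n(r)=\I_n'(r^d)$ are locally bounded, because the convex functions $\I_n$ converge. Being convex, they converge locally uniformly along a subsequence. Hence $\I$ is $C^1$ on $(V_\infty,|\Omega|)$, and $m(r)=\I'(r^d)$ is nondecreasing and convex. Thus $\mu_\infty=m(r_\infty^+)$ is finite. Moreover, there is $V_s\in[V_\infty,|\Omega|]$ such that $\I'=\mu_\infty$ on $(V_\infty,V_s)$ and $\I'$ is strictly increasing on $(V_s,|\Omega|)$. By Lemma \ref{lm:basic}(iii), $V_s$ is finite.

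We check that concavity persists across $V_\infty$. Let $\mu_n=\I_n'(V_n^+)$. For small $h>0$,
\[
2m_n(r_n+h)-m_n(r_n+2h)\le\mu_n\le m_n(r_n+h),
\]
so $\mu_n\to\mu_\infty$. Let $\tilde\I_n$ equal $\I_n$ on $(0,V_n]$ and continue affinely with slope $\mu_n$. It is concave by Lemma \ref{lm:profile}(i). For $W>\max(V,V_n)$ we have
\[
0\le\I_n(V)-\tilde\I_n(V)\le W\big(\I_n'(W)-\mu_n\big).
\]
Let $n\to\infty$ and then $W\downarrow\max(V,V_\infty)$. We find that $\tilde\I_n\to\I$ on $(0,V_s]\cap(0,|\Omega|)$. So $\I$ is concave there, with slopes at least $\mu_\infty$.

In both cases, concavity and the behaviour of $\I$ at $0$ imply that
\begin{equation}\label{e:ratio}
V\mapsto\I(V)/V\quad\text{is strictly decreasing on }(0,V_s]\cap(0,|\Omega|).
\end{equation}
If $V_s<|\Omega|$, we also get $\I'(V_s^+)=\mu_\infty\le\I'(V_s^-)<\I(V_s)/V_s$. The ratio then keeps decreasing slightly beyond $V_s$, which proves the claim in Remark \ref{rmk:cheeger}.

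\step{Step 2: Proof of (ii)}
Let $E$ be a minimiser with volume $V\in(V_s,|\Omega|)$. Let $W$ range over a countable dense subset of $[V,|\Omega|)$ which contains $V$. By Lemma \ref{lm:profile}(iii) and a diagonal argument, there are convex minimisers $K_W$ of volume $W$ which increase with $W$. For every bounded $F$ with $|F|\ge W$,
\[
\F(F)\ge\I(W)+\I'(W)(|F|-W),
\]
since this holds for $\F_n$ and $\I_n$ when $n$ is large. We take $F=E\cup K_W$ and set $\alpha(W)=|E\setminus K_W|$. By \eqref{e:cut},
\begin{equation}\label{e:slide}
0\le\F(E\cap K_W)\le\I(V)-\I'(W)\alpha(W)\le\I(V)-\I'(V)\alpha(W).
\end{equation}
As $|E\cap K_W|=V-\alpha(W)$, the strict convexity of $\I$ rules out $0<\alpha(W)<V-V_s$.

The function $\alpha$ is $1$-Lipschitz, because the sets $K_W$ are nested. It also tends to zero as $W\to|\Omega|$. This is clear if $|\Omega|<\infty$, and otherwise it follows from \eqref{e:slide}, since $\I'(W)\to\infty$. Hence $\alpha\equiv0$ and $E=K_V$.

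\step{Step 3: Connectedness}
By Step 2 we may assume that $V\le V_s$. Suppose that a minimiser $E$ splits into two sets of positive volumes $W_1,W_2$ whose perimeters add up to $P(E)$. Then their anisotropic perimeters add up as well. So $\I(V)\ge\I(W_1)+\I(W_2)$, which contradicts \eqref{e:ratio}. Thus $E$ is indecomposable.

Suppose that $\R^d\setminus E$ splits in the same way. Since $E$ is bounded, one of the two parts, say $F$, is bounded. Then $P_\Phi(E\cup F)<P_\Phi(E)$, which contradicts Lemma \ref{lm:basic}(ii). So $\R^d\setminus E$ is indecomposable too.

It follows that the supports of the measures $\chi_E\,dx$ and $\chi_{\R^d\setminus E}\,dx$ are connected. They are closed, they cover $\R^d$, and their intersection is $\partial E$. Since $\R^d$ is unicoherent, $\partial E$ is connected.

\step{Step 4: The planar case}
Let $d=2$. By Step 3 and \cite[Theorem 7]{ACMM}, $E$ is the interior of a rectifiable Jordan curve. Replacing arcs by chords does not increase $P_\Phi$, by Jensen's inequality. So $F=\co(E)$ satisfies $P_\Phi(F)\le P_\Phi(E)$ (see also \cite{McCann98}).

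Suppose that $|F|>V$, and take $t$ and $G$ as in \eqref{e:bathtub}. By \eqref{e:cut} and minimality, $\int_{F\cap G}g=\int_Eg$. If $|F\cap\{g\le t\}|=V$, this forces $E=F\cap\{g\le t\}$. Then $E$ is convex, contrary to $|F|>V$. Otherwise $t=\min g$, and the convex set $F\cap\{g=t\}$ has volume larger than $V$. Shrinking it about one of its points gives a set of volume $V$ with less energy than $E$, again a contradiction. Hence $E=F$.
\end{proof}

\appendix
\section{An approximation lemma}\label{sec:ap}

\begin{lemma}\label{lm:approx}
Let $\Phi$ and $g\ge0$ satisfy the standing assumptions. There are smooth data $(\Phi_n,g_n)$, with energies $\F_n$ and minimal values $\I_n$, such that:
\begin{itemize}
\item[(i)] the $g_n$ are nonnegative and locally uniformly bounded in $\Omega$, and $\Phi_n=\Phi$ if $\Phi(\nu)=|\nu|$;
\item[(ii)] $\F_n(F)\to\F(F)$ for every bounded set $F$ of finite perimeter;
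\item[(iii)] for $0<V<|\Omega|$ we have $\I_n(V)\to\I(V)$, and every sequence of minimisers of $\F_n$ with volume $V$ has a subsequence which converges in $L^1$ to a minimiser of \eqref{e:min}.
\end{itemize}
\end{lemma}

\begin{proof}
The function $\Phi$ is the support function of a convex body. Approximating this body by smooth bodies of positive curvature, we obtain $\Phi_n\to\Phi$ uniformly on the unit sphere. The functions
\[
\bar g_n(x)=\inf_y\big(g(y)+n|x-y|\big)
\]
are convex, coercive and $n$-Lipschitz, and they increase to $g$. Set $g_n=\bar g_n*\eta_{1/n^2}+|x|^2/n$. Then
\[
\bar g_n\le g_n\le\bar g_n+\frac{1+|x|^2}{n}.
\]
This gives (i), and (ii) follows by monotone convergence.

Since minimisers of \eqref{e:min} are bounded, (ii) implies $\limsup_n\I_n(V)\le\I(V)$. Let $E_n$ minimise $\F_n$ with volume $V$. Then $P(E_n)$ and $\int_{E_n}\bar g_1$ are bounded. Hence every subsequence has a further subsequence which converges in $L^1$ to a set $E$ of volume $V$. Along it, for every $k$,
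\[
P_\Phi(E)+\int_E\bar g_k\le\liminf_n\F_n(E_n).
\]
Letting $k\to\infty$ we obtain $\I(V)\le\F(E)\le\liminf_n\I_n(V)$, and (iii) follows.
\end{proof}

\end{document}
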